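# Discontinuous extinction transition of a population driven through a strongly disordered environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the totally asymmetric contact process with quenched binary disorder, a model of a population carried by a flow through a random habitat. Simulations of this model have suggested a continuous extinction transition, at which the survival probability decays with a broad spectrum of exponents. We prove that, for sufficiently strong disorder, the transition is discontinuous: the critical population survives with positive probability in almost every environment. The spectrum of decay exponents therefore collapses to zero, and the average size of the critical population grows linearly in time. Below the transition, the survival probability decays exponentially and the correlation length diverges on approaching the critical point, so the transition is of mixed order. We also determine the location of the critical point and the size of the jump in the limit of strong disorder.

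## 1. Introduction

When living conditions deteriorate, the chance that a population persists may vanish gradually or abruptly. The standard stochastic model for this question is the contact process [1]. In a homogeneous medium its transition is continuous, since the critical process dies out [2]. Quenched spatial disorder slows the critical dynamics down to activated scaling, but the renormalization group still predicts a continuous transition [3].

A flow can be modelled by making reproduction more likely in one direction. The strong-disorder renormalization group does not describe the extinction transition of this model [4], and Juhász [5] studied it by Monte Carlo simulations. For total asymmetry he found multiscaling of the critical survival probability $P(t)$: the exponent $-\ln P(t)/\ln t$ appeared to have a broad limiting distribution, with a mean between $0.13$ and $0.16$. The asymptotic form of the disorder average was left open.

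As noted in Ref. [5], a drifting population experiences spatial disorder as if it were time dependent. For temporal disorder, Vojta and Hoyos [6] and Barghathi, Vojta and Hoyos [7] later developed the theory of infinite-noise criticality. It again predicts a continuous transition, with an average survival probability vanishing as $1/\ln t$.

Rigorous work on spatial or layered disorder has mainly given sufficient conditions for survival or extinction [8–11], most recently for critical oriented percolation enhanced along random lines [12]. It does not determine what happens at the threshold of the disordered system. If the environment evolves independently at each site, the critical process dies out [13]. Survival at criticality is known for specially designed deterministic environments [14], and a local jump of the order parameter has been observed at junctions of chains [15].

Here we prove that the totally asymmetric model of Ref. [5] survives at its critical point when the disorder is strong. To our knowledge, this has been neither proved nor predicted before. The strategy is that of Aizenman and Newman for $1/r^2$ percolation [16]: we show that a positive order parameter cannot be small. We use block constructions [17], break points [18] and multiscale analysis in the spirit of Refs. [8, 10, 11]. The new ingredients are a bound on the frequency of bottlenecks that holds whenever the population survives, and a weighted recursion showing that bottlenecks account for the risk of extinction.

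Section 2 defines the model and states the result. The bound on bottlenecks is derived in section 3 and the recursion in section 4. They are combined in section 5, and section 6 contains a discussion. Two auxiliary lemmas are proved in the appendix.

## 2. The model and its basic properties

### 2.1. Definition of the model

Each site of $\mathbb Z$ is empty or occupied. An individual at $u$ dies with rate $\mu_u$ and places an offspring on $u+1$ with rate $\lambda_u$, where

$$\mu_u=\frac1{1+r_u},\qquad \lambda_u=\frac{r_u}{1+r_u}.\tag{1}$$

The $r_u$ are independent and form the environment $\Omega$. With probability $c\in(0,1)$ a site is *good*, $r_u=\lambda$. Otherwise it is *bad*, $r_u=w\lambda$, with $0<w<1$. This is the continuous-time form of the process simulated in Ref. [5], at asymmetry parameter $a=0$. We write

$$r=w\lambda,\qquad \varepsilon=1/(1+\lambda),$$

so that $\varepsilon$ is the smallest death rate. The symbols $\mathbb P$, $\mathbb E$ and the overbar refer to the distribution of $\Omega$.

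We use the graphical representation, with Poisson death marks on sites and Poisson arrows $u\to u+1$. A *path* runs forward in time, avoids death marks and may follow arrows. A *seed* is the process started from one individual, and a *dual seed* follows paths backward in time. The *mirror version* of a statement is obtained by reversing both space and time. A *crossing* of $[m,n]$ is a path from site $m$ to site $n$, and the *length* of this interval is $n-m$.

### 2.2. Quantities of interest

For a seed at the origin of a given environment, $P(t)$ is the survival probability and $N(t)$ is the mean number of individuals. For $m\le n$ we also define:

- $Q(m,n)$, the probability that a seed at $m$ reaches $n$, with $Q_n=Q(0,n)$;
- $\rho(m,n)$, the probability that a dual seed at $n$ reaches $m$;
- $Z(m,n)$, the mean total time for which $n$ is occupied, starting from a seed at $m$;
- $U(m,n)$, the mean of the least $t$ such that $[m,n]$ is crossed during $[0,t]$;
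- $\chi(m,n)=\sum_{u=m}^n\rho(u,n)/\mu_u$.

These depend only on the environment in $[m,n]$, and $Q(m,n)$ does not depend on site $n$. The mean crossing time $U$ increases with the interval. Since the process dies out in any finite interval, $P(\infty)=\lim_nQ_n$.

Let $m\le k<n$. A crossing uses an arrow $k\to k+1$, and these arrows have rate at most one. Taking the mean number of usable arrows gives

$$Q(m,n)\le Z(m,k),\qquad Z(m,n)\le Z(m,k)Z(k+1,n),\qquad \rho(m,n)\le\rho(m,k)Z(k+1,n).\tag{2}$$

The last inequality implies

$$\chi(m,n)\le\chi(m,k)Z(k+1,n)+\chi(k+1,n).\tag{3}$$

Consider a dual seed at $n$, restricted to $[m,n]$. If it reaches $u$, that site outlives the sites to its right by a mean time of at most $1/\mu_u$. Its mean lifetime is therefore at most $\chi(m,n)$. The mean time it spends on $m$ is $Z(m,n)$. If we restart it after each extinction until it reaches $m$, Wald's identity bounds the crossing time. Hence

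$$Z(m,n)\le\chi(m,n)\le\frac{n-m+1}{\varepsilon},\qquad U(m,n)\le\frac{\chi(m,n)}{\rho(m,n)}.\tag{4}$$

In the same way, the lifetime of the forward process in $[m,n]$, from any initial state, is bounded by a sum of independent exponential variables with means $1/\mu_u$.

Finally, follow a seed at $k\in[m,n]$ up to a stopping time of mean $\bar t$, and suppose it has reached $n$ by then with probability $q$. Waiting for a crossing of $[m,k]$, following the seed at its endpoint and repeating on failure gives

$$U(m,n)\le\frac{U(m,k)+\bar t}{q}.\tag{5}$$

The mirror version also holds. A special case is $U(m,k+1)\le[U(m,k)+1]/\lambda_k$.

### 2.3. The homogeneous limit

Suppose that all sites are bad. Put $q_\ell=Q(0,\ell)$, and let $m_\ell=\frac r{1+r}Z(0,\ell-1)$ be the mean number of birth attempts on site $\ell$. The sequence $q_\ell$ is supermultiplicative and $m_\ell$ is submultiplicative. Conditioning on the first attempt, and filling $[0,\ell-1]$ at that moment, gives

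$$q_\ell\le m_\ell\le q_\ell\Big[1+\min\Big\{(1+r)\ell,\ \sum_{i\le\ell}m_i\Big\}\Big].\tag{6}$$

The two sequences therefore have a common decay rate,

$$\gamma(r)=\inf_\ell\frac{-\ln q_\ell}{\ell}=\sup_\ell\frac{-\ln m_\ell}{\ell}.$$

Being both an infimum and a supremum of continuous functions, $\gamma$ is continuous. It is non-increasing, satisfies $\gamma(r)\ge-\ln m_1=-\ln r$, and vanishes for large $r$, where the homogeneous process survives [19].

Define $\alpha(r)$ by

$$1-c=e^{-\alpha(r)\gamma(r)}.$$

Let $r_*$ be the largest solution of $\alpha(r)=1$, and choose $r_2$ with $\alpha(r_2)=2$. Unless stated otherwise, $r_*\le r\le r_2$ from now on. All birth rates are then at least $\lambda_-=r_*/(1+r_*)$. The letter $C$ denotes positive constants that depend only on $c$ and may change from line to line.

Eq. (6) first shows that $\sum_im_i\le C$, and then that, in a bad environment,

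$$C^{-1}e^{-\gamma\ell}\le q_\ell=\rho(0,\ell)\le e^{-\gamma\ell},\qquad Z(0,\ell)\le Ce^{-\gamma\ell},\qquad\chi(0,\ell)\le C.\tag{7}$$

The mean lifetime of a seed there is also at most $C$. If the sites strictly between $m$ and $m+\ell$ are bad and $\ell\ge1$, then

$$C^{-1}e^{\gamma\ell}\le U(m,m+\ell)\le Ce^{\gamma\ell}.\tag{8}$$

The upper bound follows from (5). The lower bound holds because a crossing during $[0,t]$ has probability at most $tq_{\ell-1}$.

### 2.4. The absorbing phase transition at strong disorder

Let $\lambda_c=\inf\{\lambda:\overline P(\infty)>0\}$. The averages $\overline{Q_n}$ are supermultiplicative, so a correlation length is defined by

$$\xi^{-1}=\lim_{n\to\infty}\frac{-\ln\overline{Q_n}}n=\inf_n\frac{-\ln\overline{Q_n}}n.\tag{9}$$

**Theorem.** *For every $c\in(0,1)$ there is $w_0>0$ such that, for $w<w_0$, the critical point $\lambda_c$ is finite and the following hold.*

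*(a) At $\lambda=\lambda_c$ we have $\overline P(\infty)\ge c/2$, and $P(\infty)>0$ in almost every environment.*

*(b) For $\lambda<\lambda_c$, the length $\xi$ is finite and $\overline P(t)$ decays exponentially. Moreover, $\xi\to\infty$ as $\lambda\uparrow\lambda_c$.*

*(c) At $\lambda=\lambda_c$, the exponent $-\ln P(t)/\ln t$ tends to zero almost surely and in the mean. The ratio $\overline N(t)/t$ stays between two positive constants for large $t$.*

*(d) As $w\to0$,*

$$w\lambda_c\to r_*,\qquad \overline P(\infty)\big|_{\lambda=\lambda_c}\to c\sum_{\ell\ge0}(1-c)^\ell q_\ell(r_*).$$

## 3. A necessary condition for survival

A *bottleneck* is a site $n$ at which $Z(0,n)$ falls to a value of order one. Put

$$\pi(x)=\mathbb P\big[Z(0,n)\le x\text{ for some }n\ge0\ \big|\ 0\text{ is good}\big].$$

**Lemma 1.** *If $\xi=\infty$, then $\alpha>1$ and $\pi(x)\le Cx(\alpha-1)$ for all $x>0$.*

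*Proof.* We first show that, for all $n\ge1$ and $s>0$,

$$\mathbb P[Z(1,n)\le1/s]\le\frac{4n}{\varepsilon s}.\tag{10}$$

Suppose that this probability, call it $f$, is larger. Then $s>4$. Cut the half-line into segments of $n$ sites, and call a segment a barrier if its value of $Z$ is at most $1/s$. The numbers $G_i$ of sites in the gaps before successive barriers are independent, with mean at most $n/f$. If $R_k$ is the right end of the $k$th barrier, Eqs. (2) and (4) give

$$Z(0,R_k)\le\prod_{i\le k}\frac{1+G_i/\varepsilon}{s}.$$

Each factor has mean at most $1/2$, so $\overline{Q_M}\le2^{-k}+\mathbb P[R_k\ge M]$. For $k=\lfloor Mf/2n\rfloor$, both terms are exponentially small in $M$. This contradicts $\xi=\infty$ and proves (10).

Since $Z(0,n)\ge\lambda_-^n$, integrating (10) shows that $\mathbb E[1/Z(0,n)]$ grows at most quadratically in $n$.

Now let $\nu\ge0$ be a stopping time for the environment read from left to right, and put $\Lambda=\mathbb E[1/Z(0,\nu);\nu\le M]$. Apply the stopping rule $k$ times in succession, each time starting from the next unread site. By independence and (2),

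$$\Lambda^k\le\sum_{n<k(M+1)}\mathbb E[1/Z(0,n)].$$

The right side is polynomially bounded in $k$, so $\Lambda\le1$. Letting $M\to\infty$ gives $\mathbb E[1/Z(0,\nu);\nu<\infty]\le1$.

Choose $\nu$ as follows. Let $g\ge0$ be the first good site, and stop at the first $n\ge g$ with $Z(g,n)\le x$. By (2) and (7), $Z(0,\nu)\le Cxe^{-\gamma g}$. Therefore

$$1\ge\frac{c\,\pi(x)}{Cx}\sum_{g\ge0}e^{-(\alpha-1)\gamma g}.$$

We have $\pi(x)>0$, because a long enough string of bad sites produces a bottleneck. Both claims follow. ∎

## 4. Multiscale analysis

Throughout this section, $K$ is an integer that is sufficiently large depending on $c$, and $\varepsilon$ is sufficiently small depending on $c$ and $K$. The constants $C$ do not depend on $K$.

### 4.1. Regular intervals

Put

$$\ell_0=\Big\lceil\frac{3}{4\gamma}\ln\frac1\varepsilon\Big\rceil,\qquad t_0=\varepsilon^{-7/8}.$$

A *long run* of an interval is a maximal string of at least $\ell_0$ bad sites in it.

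Suppose that $u$ is good and that the sites strictly between $u$ and $u'>u$ are bad and fewer than $\ell_0$. Then $U(u,u')\le C\varepsilon^{-3/4}$ by (8). The individual at $u$ lives until time $t_0$ with probability at least $1-\varepsilon^{1/8}$. By Markov's inequality,

$$\text{a seed at }u\text{ reaches }u'\text{ within time }t_0\text{ with probability at least }1-C\varepsilon^{1/8}.\tag{11}$$

The mirror version holds too.

Fix a small absolute constant $p\le1/4$, specified in the appendix, and set

$$v=cp/2000,\qquad b=pv,\qquad b'=b\lambda_-/14.$$

An interval is *$\ell$-regular* if:

- **(R1)** every subinterval of length at most $3\ell$ has $U\le b\ell/\varepsilon$;
- **(R2)** for every subinterval of length $\ell$, with probability at least $1-p$ some path stays inside it during $[0,3v\ell/\varepsilon]$.

The next two lemmas concern a fixed environment. They and their mirror versions are proved in the appendix.

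**Lemma 2.** *If $[m,n]$ is $\ell$-regular, then $U(m,n)\le(n-m+\ell)/\varepsilon$. Moreover, for $(m+n)/2\le m'\le n$,*

$$Q(m,m')-Q(m,n)\le Ce^{-(n-m)/C\ell}.$$

**Lemma 3.** *There is $\zeta=\zeta(c)>0$ with the following property. Let $L\ge40/c$, and let $J=[m,n]$ have length at most $4L$. Suppose that $J$ has at most $\zeta L$ long runs and that*

$$\sum_{u\in J\ \rm good}[1-Q(u,n)]\le\zeta L.$$

*(i) For each good $u\in J$, the probability that a seed at $u$ reaches $n$, but takes longer than $b'L/\varepsilon$ to do so, is at most $1/4$.*

*(ii) Suppose that $J$ has $G\ge cL/10$ good sites. Among the first $\lceil G/4\rceil$ of them, at least one has $Q(u,n)\ge1-p/4$. A seed at any such site survives inside $J$ for time $3vL/\varepsilon$ with probability at least $1-p$.*

### 4.2. Alarms and their weights

Let $L_0=\lceil\ln^2\varepsilon\rceil$ and $L_k=K^kL_0$. The *block* of level $k$ at $y$ is $[y,y+4L_k]$. We shall equip it with an *alarm* $\sigma_k(y)$, which is a site of the block or $\infty$. The alarm is a translation-covariant stopping time for the environment read rightwards from $y$. We say that the block *rings* at $\sigma_k(y)$ if this is finite. The construction will guarantee:

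**(G$_k$)** If $y\le n\le y+4L_k$ and $n<\sigma_k(y)$, then $[y,n]$ is $L_k$-regular.

The *weight* of a ring at $n$ is

$$Y_k(y,n)=\chi(y,n)+L_k\,\rho(y,n)/\varepsilon\ \ge1.$$

Define

$$h_k=\mathbb P[\sigma_k(0)<\infty],\qquad X_k=\mathbb E[Y_k(0,\sigma_k(0));\sigma_k(0)<\infty],$$

and let $H_k=\sum_{j\le k}h_j$ and $S_k=\sum_{j\le k}X_j$. Note that $H_k\le S_k$.

Since $\rho(u,n)$ increases with $u$, for $y\le y'\le n$ we have

$$\chi(y,n)\le\chi(y',n)+(y'-y)\,\rho(y',n)/\varepsilon.\tag{12}$$

In particular, if $j\le k$ and $y'-y\le4L_{k+1}$, then

$$Y_{k+1}(y,n)\le5K^{k+1-j}\,Y_j(y',n).\tag{13}$$

By (4) and (12), a ring of small weight produces a bottleneck. Our aim is to show that the weights stay bounded on average as the level increases.

A block of level $0$ rings at the first site $n$ at which one of two things happens inside the block: the last $\ell_0$ sites are all bad, or $[n-L_0,n]$ contains fewer than $cL_0/2$ good sites.

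At a given $n$, the first event has probability at most $\varepsilon^{3/4}$, and the weight is then at most $CL_0\varepsilon^{-1/4}$ by (7). The second event has probability at most $e^{-L_0/C}$. Thus

$$X_0\le CL_0^2\big(\varepsilon^{1/2}+\varepsilon^{-1}e^{-L_0/C}\big)\to0\qquad(\varepsilon\to0).\tag{14}$$

If $n$ precedes the alarm, (11) shows that each good seed in $[y,n]$ reaches $n$ within time $4L_0t_0$ with probability at least $1-CL_0\varepsilon^{1/8}$. Eqs. (5) and (8) then give $U(y,n)\le C\varepsilon^{-3/4}+8L_0t_0$, which proves (R1). Lemma 3(ii) gives (R2). Hence (G$_0$) holds.

### 4.3. Sparse intervals

Assume that the alarms of levels $j\le k$ have been defined and satisfy (G$_j$). For a given *origin* $y$, let $B_{j,i}$ be the block of level $j$ at $y+iL_j$, where $i\ge0$.

Any subinterval of $[y,n]$ of length at most $3L_j$ lies in one of the $B_{j,i}$. Consequently, a subinterval of $[y,n]$ is $L_j$-regular if it meets no level-$j$ block that has rung by site $n$.

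**Lemma 4.** *Suppose that no block $B_{k,i}$ has rung by $n$. Then, for every good $u\in[y,n]$,*

$$2-Q(u,n)-\rho(y,u)\le\frac1K+C\sum_{j<k}\ \sum_{i:\,B_{j,i}\text{ has rung by }n}\exp\Big[-\frac{{\rm dist}(u,B_{j,i})}{CL_{j+1}}\Big].\tag{15}$$

*Proof.* We may assume that each block in the sum is farther than $L_{j+1}$ from $u$, since the bound is otherwise trivial. Let $x_l=\min(2^lL_1,n-u)$, stopping when $n-u$ is reached.

The interval $[u,u+x_0]$ has no long run. By (11), $1-Q(u,u+x_0)\le CL_1\varepsilon^{1/8}$.

For $l\ge1$, let $j\le k$ be the lowest level none of whose rung blocks meets $[u,u+x_l]$. Lemma 2 gives

$$Q(u,u+x_{l-1})-Q(u,u+x_l)\le Ce^{-x_l/CL_j}.$$

The terms with $j=0$ sum to at most $Ce^{-K/C}$. If $j\ge1$, some rung block $B$ of level $j-1$ has $L_j<{\rm dist}(u,B)\le x_l$. The terms attributed to a given $B$ sum to at most $Ce^{-{\rm dist}(u,B)/CL_j}$. Adding the mirror estimate proves (15). ∎

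From now on assume also that $S_k\le K^{-11}$. For $j<k$ write $d=k-j$ and

$$D_j=d+\lceil K^{d+10}h_j\rceil.$$

A block $B_{j,i}$ with $j<k$ that starts in $[y,y+4L_{k+1}]$ is *crowded* if at least $D_j$ of the blocks $B_{j,i-5},B_{j,i-10},\dots$ ring. These blocks are disjoint and lie to its left, so being crowded is independent of the block's own environment.

At most $5K^{d+1}$ blocks of level $j$ start in this range. Each is crowded with probability at most

$$\big(5eK^{d+1}h_j/D_j\big)^{D_j}\le K^{-8d}.$$

Together with (13), this gives

$$\mathbb E\Big[\sum_{\text{crowded blocks that ring}}Y_{k+1}(y,\text{site of the ring})\Big]\le\sum_{j<k}25K^{2-6d}X_j\le\sum_{j<k}K^{j-k}X_j.\tag{16}$$

Call $[y,n]$ *sparse* if $n\le y+4L_{k+1}$ and, with origin $y$, neither a level-$k$ block nor a crowded block has rung by $n$. A sparse interval is $L_k$-regular. At most $5D_j$ blocks of level $j<k$ have rung by $n$, and

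$$\sum_{j<k}5D_jL_{j+1}\le5L_k\sum_{d\ge1}(d+1)K^{1-d}+5K^{11}H_kL_k\le20L_k.$$

In particular, the rung blocks of level $0$ cover at most $20L_k$ sites. Sum (15) over $u$ and recall the definition of the level-$0$ alarm. We obtain a constant $A_0=A_0(c)$ such that, in every sparse interval:

- **(S1)** $\sum_{u\ \rm good}[2-Q(u,n)-\rho(y,u)]\le A_0L_k$;
- **(S2)** there are at most $A_0L_k$ long runs, and any $x$ consecutive sites include at least $\frac c3(x-A_0L_k)$ good ones.

For $K\ge A_0/\zeta$, Lemma 3 and its mirror version therefore apply, with $L=L_{k+1}$, to a sparse interval and to its subintervals.

We also need a rule that protects a single seed. A block $B_{j,i}$ with $j\le k$ is *exposed* if $i\le K^2$, or if at least $i^3$ of the blocks $B_{0,i},\dots,B_{j-1,i}$ ring. For $i>K^2$ these blocks lie to its left, and Markov's inequality shows that it is exposed with probability at most $i^{-3}$.

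Let $\tau_k(y)$ be the first site at which a crowded or exposed block with origin $y$ rings. This is a stopping time. By (12) and (16),

$$\mathbb E[\chi(y,\tau_k(y));\tau_k(y)<\infty]\le S_k\Big[1+\sum_{i\le K^2}(i+1)+\sum_{i>K^2}\frac{i+1}{i^3}\Big]\le K^5S_k.\tag{17}$$

Suppose that $y$ is good, $n<\tau_k(y)$ and $y\le n\le y+4L_{k+1}$. Every level-$k$ block starting in $[y,n]$ is exposed, so $[y,n]$ is sparse. No block with $i\le K^2$ has rung by $n$, and at most $i^3$ blocks have rung for each larger $i$. Hence (15) gives

$$Q(y,n)\ge1-\frac1K-C\sum_{i>K^2}i^3e^{-i/CK}\ge\frac34.\tag{18}$$

### 4.4. The next level

Put $A=\lceil14A_0/c\rceil$ and $s=b'L_{k+1}/\varepsilon$. With origin $y$, let $n_0$ be the first site at which a level-$k$ block rings. Let $n_1$ be the first good site after $n_0$, and put $m_0=\max(y,n_0-AL_k)$.

We define $\sigma_{k+1}(y)$ as the smallest of the following sites, provided that it lies in $[y,y+4L_{k+1}]$, and as $\infty$ otherwise:

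- **(A1)** the first ring of a crowded block;
- **(A2)** the first $n$ with $n_0<n<n_1$ and $U(m_0,n)>s$;
- **(A3)** $\tau_k(n_1)$.

This is a stopping time. Rule (A2) refers to the true crossing time, which prevents constant factors lost in the estimates from accumulating over the levels.

**Lemma 5.** *Property (G$_{k+1}$) holds, and there is $C_0=C_0(c)$ such that*

$$X_{k+1}\le C_0K^{1-\alpha}h_k+\frac{C_0}KX_k+\sum_{j<k}K^{j-k}X_j.\tag{19}$$

*Proof of (G$_{k+1}$).* Let $n<\sigma_{k+1}(y)$ lie in the block. If $n_0>n$, redefine $n_0=n+1$ and adjust $m_0$ and $n_1$ accordingly. The intervals $J_1=[y,n_0-1]$ and $J_2=[n_1,n]$ are sparse or empty.

Lemma 2 on $[m_0,n_0-1]$, followed by two single steps of (5), gives

$$U(m_0,n_0+1)\le CL_k/\varepsilon\le s.\tag{20}$$

If $n<n_1$, then $U(m_0,n)\le s$, by (20) or because (A2) has not occurred. If $n\ge n_1$, the same reasoning and one more step give $U(m_0,n_1)\le2s/\lambda_-$. By (18) and Lemma 3(i), a seed at $n_1$ reaches $n$ within time $s$ with probability at least $1/2$. In both cases (5) yields $U(m_0,n)\le6s/\lambda_-$.

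If $m_0>y$, then $[m_0,n_0-1]$ contains more than $4A_0L_k$ good sites by (S2). By (S1), one of them, $u$, has $\rho(y,u)\ge3/4$. The mirror versions of Lemma 3(i) and of (5) give

$$U(y,n)\le2[U(u,n)+s]\le14s/\lambda_-=bL_{k+1}/\varepsilon.$$

This bound also holds if $m_0=y$, so (R1) is proved.

Since (A2) has not occurred, (8) shows that the string of bad sites following $n_0$ has at most $C\ln(L_{k+1}/\varepsilon)\le L_k$ sites in $[y,n]$. Any subinterval of length $L_{k+1}$ therefore shares at least $L_{k+1}/3$ consecutive sites with $J_1$ or $J_2$. By (S2), at least $cL_{k+1}/10$ of these are good. Lemma 3(ii) gives (R2).

*Proof of (19).* The contribution of (A1) is bounded by (16).

For the other two rules we need $n_0\le y+4L_{k+1}$. Let $y'$ be the start of a level-$k$ block that rings at $n_0$, and put $Y=Y_k(y',n_0)$. There are at most $5K$ possible blocks, so

$$\mathbb P[n_0\le y+4L_{k+1}]\le5Kh_k,\qquad\mathbb E[Y;\,n_0\le y+4L_{k+1}]\le5KX_k.\tag{21}$$

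Condition on the environment up to $n_0$. The sites beyond it are independent and have their original distribution.

Suppose that (A2) occurs at $n=n_0+\ell$. Eqs. (5), (7) and (20) give

$$s<U(m_0,n)\le Ce^{\gamma\ell}L_k/\varepsilon.$$

Hence $e^{\gamma\ell}\ge K/C$. A string of bad sites this long has conditional probability at most $CK^{-\alpha}$. By (12), $\chi(m_0,n_0)\le AY$, so (3) and (7) yield

$$\chi(m_0,n)\le C(1+Y/K).$$

By (4), $\rho(m_0,n)\le\chi(m_0,n)/s$. Using (12) again,

$$Y_{k+1}(y,n)\le\chi(m_0,n)+\frac{5L_{k+1}}\varepsilon\rho(m_0,n)\le\Big(1+\frac5{b'}\Big)\chi(m_0,n)\le C\Big(1+\frac YK\Big).$$

With (21) and $\alpha\ge1$, rule (A2) contributes at most $CK^{1-\alpha}h_k+CX_k/K$.

Suppose that (A3) occurs at $\tau=\tau_k(n_1)$. Eqs. (3), (4) and (7) give $\chi(n_0+1,\tau)\le C\chi(n_1,\tau)$. Eqs. (2)–(4) and (13) then give

$$Y_{k+1}(y,\tau)\le Y_{k+1}(y,n_0)Z(n_0+1,\tau)+\chi(n_0+1,\tau)\le CKY\chi(n_1,\tau).$$

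The environment from $n_1$ onwards is conditioned only on its first site being good, which costs a factor $1/c$ in (17). With (21), rule (A3) contributes at most $CK^7S_kX_k\le X_k/K$. ∎

Summing (19) over the levels gives the recursion we need. As long as $S_k\le K^{-11}$,

$$S_{k+1}\le X_0+C_0K^{1-\alpha}H_k+\tfrac14S_k.\tag{22}$$

## 5. Behaviour at the transition

### 5.1. A gap in the order parameter

There are two situations in which (22) can be iterated indefinitely.

*(I) The exponent $\alpha>1$ is fixed.* Choose $K$ so large that $C_0K^{1-\alpha}\le1/4$. Then $S_{k+1}\le X_0+S_k/2$. By (14) and induction, $S_k\le2X_0\le K^{-11}$ for all $k$ when $\varepsilon$ is small.

*(II) We have $\xi=\infty$, and $\alpha-1\le\Delta$ for a sufficiently small $\Delta=\Delta(c,K)>0$.* Put $x=4C_0$. With origin $0$, the blocks $B_{j,1}=[L_j,5L_j]$ are disjoint and do not contain $0$. Let $E_j$ be the event that $B_{j,1}$ rings with weight at most $x$. If it does so at $n$, then (4) and (12) give

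$$Z(0,n)\le\chi(0,n)\le Y_j(L_j,n)\le x.$$

The events $E_j$ are independent of each other and of site $0$. By Lemma 1,

$$1-\exp\Big(-\sum_{j\le k}\mathbb P[E_j]\Big)\le\pi(x)\le C\Delta.$$

Thus $\sum_{j\le k}\mathbb P[E_j]\le C\Delta$ for small $\Delta$. Markov's inequality gives $h_j\le\mathbb P[E_j]+X_j/x$, so

$$H_k\le C\Delta+\frac{S_k}{4C_0}.$$

Eq. (22) becomes $S_{k+1}\le X_0+C\Delta+S_k/2$. If $\Delta$ and $\varepsilon$ are small enough, induction again gives $S_k\le K^{-11}$ for all $k$.

In either situation, $\sum_kh_k\le K^{-11}$. For fixed $y\le n$ and large $k$, the only level-$k$ block that can ring by $n$ is $B_{k,0}$. By the Borel–Cantelli lemma, Lemma 4 therefore applies almost surely for some $k$. Averaging (15) gives, for all $y\le u\le n$,

$$\mathbb E\big[2-Q(u,n)-\rho(y,u)\ \big|\ u\text{ good}\big]\le\frac1K+CK\sum_jh_j\le\frac2K.\tag{23}$$

Letting $n\to\infty$, we obtain

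$$\mathbb E[P(\infty)\mid0\text{ good}]\ge1-2/K.\tag{24}$$

### 5.2. The critical point

Fix a large $K$, take $\Delta<1$ as in (II), and choose $r_1$ with $\alpha(r_1)=1+\Delta$. For $r_*/w\le\lambda\le r_1/w$ we have $\varepsilon\le w/r_*$, so $\varepsilon$ is uniformly small when $w$ is small. Three facts follow.

- By Lemma 1, $\xi<\infty$ at $\lambda=r_*/w$. By monotonicity, the same holds for all smaller $\lambda$.
- By (I), applied with a larger value of $K$, the population survives at $\lambda=r_1/w$.
- By (II), at every $\lambda$ in this range, either $\xi<\infty$ or (24) holds.

The function $\overline P(\infty)=\inf_n\overline{Q_n}$ is an infimum of continuous non-decreasing functions of $\lambda$, so it is right-continuous. In the range considered, it is either zero or at least $c(1-2/K)$. It is therefore positive at $\lambda_c$, and (23) and (24) hold there.

By ergodicity, almost every environment contains a site $u>0$ from which survival has positive probability. A seed at the origin reaches $u$ with positive probability. This proves (a).

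The same alternative shows that $\xi<\infty$ for $\lambda<\lambda_c$. The lifetime bound of section 2.2 gives

$$\overline P(t)\le\overline{Q_n}+2^{n+1}e^{-\varepsilon t/2}.$$

Taking $n=\lfloor\varepsilon t/4\rfloor$ proves exponential decay. By (9), $\xi^{-1}$ is upper semicontinuous in $\lambda$. It vanishes at $\lambda_c$, so it tends to zero as $\lambda\uparrow\lambda_c$. This proves (b).

As $w\to0$, we may take $K$ arbitrarily large and $r_1$ arbitrarily close to $r_*$. Hence $w\lambda_c\to r_*$. The first good site lies at $\ell$ with probability $c(1-c)^\ell$, and it is then reached with probability $q_\ell(r)$. Survival requires reaching it. By (24), the average probability of surviving from there tends to one. This proves (d).

### 5.3. Critical dynamics

Let $\lambda=\lambda_c$. Almost sure convergence of $-\ln P(t)/\ln t$ to zero follows from (a).

For convergence in the mean, take $n=\lceil t^2\rceil$. The probability of reaching $n$ by time $t$ is at most $(et/n)^n$, whereas $Q_n\ge\lambda_-^n$. Thus $P(t)\ge Q_n/2$ for large $t$, uniformly in $\Omega$. Conditioning on the first visit to $n$ gives $Z(0,n)\le Q_n(n+1)/\varepsilon$, so (10) implies

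$$\mathbb P[Q_n\le1/s]\le\frac{4(n+1)^2}{\varepsilon^2s}.$$

The variables $-\ln P(t)/\ln t$ are therefore uniformly integrable for large $t$, and their mean tends to zero.

Finally, consider $[0,n]$ for large $n$. Use (23), Markov's inequality and the law of large numbers, with $K$ large. With $\mathbb P$-probability at least $c^2/2$, all of the following hold:

- the sites $0$ and $n$ are good;
- $Q(0,n)\ge1-p/4$ and $\rho(0,n)\ge3/4$;
- all hypotheses of Lemma 3 and of its mirror version hold with $L=n$.

In such an environment, let $b'n/\varepsilon\le t\le3vn/\varepsilon$. With probability at least $1-p$, the seed at $0$ survives inside $[0,n]$ until time $t$. With probability at least $1/2$, a crossing of $[0,n]$ starts at a non-negative time and ends at the point $(n,t)$. If both events occur, the two paths meet and $n$ is occupied at time $t$.

The average occupation probability is thus at least $c^2/8$ for $\varepsilon t/3v\le n\le\varepsilon t/b'$. Since $b'<v$, the number of such sites is proportional to $t$. Conversely, $N(t)\le1+t$, because the front advances with rate at most one. This proves (c) and completes the proof of the theorem. ∎

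## 6. Discussion

We have shown that a population driven through a strongly disordered environment has a mixed-order extinction transition. Near $r_*$, strings of bad sites alone almost suffice to stop it. Additional bottlenecks must then be rare if it is to survive at all, and when they are rare it survives with high probability.

In the notation of Ref. [5], the critical exponents are $\delta=\delta_{\rm typ}=0$ and $\eta=1$. In the regime of the theorem, a broad spectrum of decay exponents can only be a transient. The estimates reported in Ref. [5] move in this direction as the disorder increases: from $w=0.8$ to $w=0.2$, $\delta_{\rm typ}$ falls from $0.16$ to $0.13$ and $\eta_{\rm typ}$ rises from $0.32$ to $0.55$.

The theorem also excludes, for this model, the decay $\overline P(t)\sim1/\ln t$ that an analogy with Refs. [6, 7] would suggest. It does not treat the temporally disordered process of those papers, and the following comparison is only heuristic. Their renormalization flow is of Kosterlitz–Thouless type, as are those for disordered bosons [20] and for the Derrida–Retaux model [21]. On its critical trajectory, the rate at which a favourable stretch is eliminated at logarithmic scale $\Gamma$ is approximately $2/\Gamma^2$. This rate is integrable, which suggests that $1/\ln t$ describes $\overline P(t)-\overline P(\infty)$ rather than $\overline P(t)$ itself.

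Our proof requires total asymmetry, and the threshold $w_0$ is not explicit. We do not claim that it covers the values of $w$ simulated in Ref. [5]. It remains open whether the jump persists for all $w<1$ and for partial asymmetry, and how fast $\xi$ diverges.

## Appendix

### Proof of Lemma 2

Put $T=v\ell/\varepsilon$ and $R=\lfloor(n-m)/\ell\rfloor$. If $R<3$, the first claim follows from (R1) and the second is trivial. Otherwise let $x_i=m+i\ell$ for $0\le i<R$, let $x_R=n$, and put $M=R-2$.

For $0\le i\le M$ and $j\in\mathbb Z$, call the vertex $(i,j)$ *open* if both of the following occur:

- $[x_i,x_{i+2}]$ is crossed during $[jT,(j+1)T]$;
- some path stays in $[x_{i+1},x_{i+2}]$ throughout $[jT,(j+3)T]$.

By regularity and Markov's inequality, a vertex is open with probability at least $1-2p$. The dependence between vertices has bounded range. Draw oriented edges from $(i,j)$ to $(i+1,j+1)$ and $(i+1,j+2)$.

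Paths make unit jumps, so two paths whose spatial order is reversed must meet. The second path belonging to $(i,j)$ therefore meets the crossing of $(i,j)$, and later meets the crossing of each open successor. Consequently, an open oriented path $(i,j_i)_{0\le i\le M}$ yields a crossing of $[m,n]$. This crossing starts during $[j_0T,(j_0+1)T]$ and visits $x_{i+1}$ during $[j_iT,(j_i+1)T]$.

A field with bounded-range dependence and marginals close enough to one dominates independent percolation of any prescribed density below one [22]. We fix $p$ so small that the standard contour and edge estimates for oriented percolation (Ref. [17], sections 10 and 11) give the following.

1. With probability at least $1/2$, an open path joins $(0,0)$ to column $M$.
2. Except with probability $Ce^{-M/C}$, there is an open path with $j_0\ge0$ and $j_M\le1.1M$, and another with $j_0\le-1$ and $j_M\ge1.9M$.

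By the first statement, $[m,n]$ is crossed within time $2RT$ with probability at least $1/2$. Independent repetition gives $U(m,n)\le4RT\le(n-m)/\varepsilon$.

For the second claim we may assume that $R$ is large. Take $i=\lfloor R/2\rfloor-1$, so that $x_{i+1}\le m'$. The two paths in the second statement satisfy $j_i\le i+0.1M$ and $j_i\ge2i-0.1M$, respectively. They give one crossing that starts at a time $\ge0$ and visits $x_{i+1}$ at a time $t_1$, and another that starts at a time $\le0$ and visits $x_{i+1}$ at a time $t_2>t_1$.

Suppose that a path from $(m,0)$ visits $x_{i+1}$ at time $t$. If $t\ge t_1$, it meets the first crossing. If $t\le t_2$, it meets the second. In either case the seed reaches $n$, which proves the claim.

Regularity is invariant under reversal of space and time, and we used nothing else about the rates. The mirror version follows. ∎

### Proof of Lemma 3

*(i)* Start a seed at the given good site, and let $l_u$ be the time at which it first reaches $u$. The time $l_u$ is independent of the death marks on sites $\ge u$ and of the arrows leaving those sites.

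We first bound how slowly a path from $(u,l_u)$ can advance. Starting at time $l_u$, wait for a death mark on $u$, then for the next one on $u+1$, and so on. The waiting times $e_u,e_{u+1},\dots$ are independent and exponential, with rates $\mu_u,\mu_{u+1},\dots$. Any path from $(u,l_u)$ that reaches $u'$ does so within time

$$\sum_{i=u}^{u'-1}e_i\le2\sum_{i=u}^{u'-1}\frac1{\mu_i}+W_u,\qquad W_u=\sup_{u''\ge u}\sum_{i=u}^{u''-1}\Big(e_i-\frac2{\mu_i}\Big).\tag{25}$$

Since $\mu_i\ge\varepsilon$, the exponentials of $\varepsilon/2$ times the partial sums form a supermartingale. Hence $W_u>t$ has probability at most $e^{-\varepsilon t/2}$, and $W_u^2$ has mean at most $8/\varepsilon^2$.

For a good site $u<n$, let $u^+$ be the next good site or $n$, whichever comes first. Call a reached good site $u<n$ a *relay* if the descendants of $(u,l_u)$ reach $u^+$ within time $t_0$ and also reach $n$. Let $F$ be the number of reached good sites $u<n$ that are not relays. By the hypotheses and (11), $F$ has mean at most

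$$2\zeta L+CL\varepsilon^{1/8}\le3\zeta L.$$

On the event $l_n<\infty$, cut the interval from the initial site to $n$ at the relays. A piece running from a relay $u$ to $u^+$ takes time at most $t_0$. Every other piece contains a good site that is not a relay. There are thus at most $F$ such pieces, and they contain at most $2F$ good sites. The descendants of the left end of each piece reach $n$, so (25) applies to it. By the Cauchy–Schwarz inequality,

$$l_n\le4Lt_0+\frac{4F}\varepsilon+8(1+r)L+\Big(F\sum_uW_u^2\Big)^{1/2},$$

where the sum runs over the reached good sites $u<n$. The mean of $l_n\mathbf 1_{\{l_n<\infty\}}$ is therefore at most

$$\frac L\varepsilon\Big(4\varepsilon^{1/8}+12\zeta+C\varepsilon+\sqrt{96\zeta}\Big).$$

This is at most $b'L/4\varepsilon$ when $\zeta$ and $\varepsilon$ are small. Markov's inequality proves (i).

*(ii)* Take $\zeta\le cp/160$. Among the first $\lceil G/4\rceil$ good sites, one has $1-Q(u,n)\le4\zeta L/G\le p/4$. Start a seed at any site $u_0$ with these properties.

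For a reached site $u>u_0$, let $t_u$ be the last time at which an arrow from the seed's descendants enters $u$. This time is again independent of the marks on, and the arrows leaving, sites $\ge u$.

Put $\theta=p/16\varepsilon$. Call a reached good site $u\in(u_0,n]$ a *step* if it has no death mark during $[t_u,t_u+\theta]$ and the descendants of $(u,t_u+\theta)$ reach $n$. The mean number of reached good sites in $(u_0,n]$ that are not steps is at most $Gp/16+\zeta L$. This number exceeds $G/4$ with probability at most $p/2$. Hence, with probability at least $1-p$, the seed reaches $n$ and there are at least $G/4$ steps.

If $u<u'$ are steps, then $t_{u'}\ge t_u+\theta$. The seed therefore survives inside $J$ for a time of at least

$$\frac{G\theta}4\ge\frac{cpL}{640\,\varepsilon}\ge\frac{3vL}\varepsilon.$$

Both parts use the birth rates only through (11) and the stated hypotheses, so their mirror versions hold as well. ∎
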